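\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Der}{Der}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\pr}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Conjecture}[Proposition]{Conjecture}

\begin{document}

\title[Verma modules and prime ideals.]
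{Verma modules and prime ideals for Lie algebras of vector fields and for the Virasoro algebra.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all non-zero prime and primitive ideals in the enveloping algebra of the Lie algebra of polynomial, or Laurent polynomial, vector fields in any number of variables. The primitive ones are the annihilators of tensor products of (generalized) Verma modules placed at distinct points, each degenerate Verma module being replaced by the image of a morphism of degree~1. We also prove the conjecture of Petukhov and Sierra that $U(\Vir)/(C-c)$ is simple for $c\neq0$. This gives the complete list of prime ideals of $U(\Vir)$.
\end{abstract}
\maketitle

\section{Introduction.}

The study of two-sided ideals in the enveloping algebras of the Witt and Virasoro algebras goes back at least to Conley and Martin \cite{CM}, who computed the annihilators of the modules of densities. Iyudu and Sierra \cite{IS} showed that the proper quotients of $U(\Vir)/(C-c)$ have finite Gelfand--Kirillov dimension. Petukhov and Sierra \cite{PS} found the Poisson primitive ideals of the symmetric algebra, and Pham \cite{P} attached primitive ideals of $U(\Vir)$ to them (see also \cite{PT}). To our knowledge two problems have remained open. One is to find all the primitive ideals. The other is the conjecture of Petukhov and Sierra that $U(\Vir)/(C-c)$ is simple for $c\ne0$, which Feigin, Kanel-Belov and Khoroshkin \cite{FKK} have reduced to a conjecture of Etingof.

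We solve both problems, the first one for vector fields in any number of variables. The non-zero prime ideals are listed in Theorem~\ref{th:prime} and the non-zero primitive ideals in Theorem~\ref{th:prim}. The lists have no repetitions and are given in terms of ideals for finite-dimensional Lie algebras. In one variable all prime ideals turn out to be completely prime. The conjectures of Etingof and of Petukhov and Sierra are proved in Section~\ref{sec:vir}.

Our treatment of degenerate Verma modules resembles that of Rudakov \cite{R2} for $E(5,10)$. He assembles the degenerate $\fg_0$-modules into an algebra, writes the morphisms of degree~1 as one operator $\nabla$ with $\nabla^2=0$, and multiplies such operators to reach higher degrees. For vector fields $\nabla$ is the de Rham differential, as in \cite{R1}. We show that the enveloping algebra acts on the image of $\nabla$ by all operators of the form $\nabla b$, and that this nearly persists for a product of several $\nabla$'s on a tensor product. This lets us transfer ideals to a noetherian algebra. Two ideas are borrowed: the cover of a module, due to Billig and Futorny \cite{BF}, and the use of multiplication operators inside the image of the enveloping algebra, as in \cite{LLZ} and \cite{FKK}.

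We do not determine all inclusions between the prime ideals. For $E(5,10)$ we can only offer a conjecture.

\section{Verma modules.}

Fix $d\geq1$ and a non-zero polynomial $\varphi$, and let
\[
\OO=\CC[x_1,\dots,x_d][\varphi^{-1}],\qquad X=\operatorname{Spec}\OO,\qquad L=\Der\OO,\qquad U=U(L).
\]
For $\varphi=1$ we get the polynomial vector fields, and for $\varphi=x_1\cdots x_d$ the vector fields on a torus. The Witt algebra is the case $d=1$, $\varphi=x$.

Let $D$ be the algebra of differential operators on $X$, and put $\OO_r=\OO^{\otimes r}$, $D_r=D^{\otimes r}$. Recall that $D_r$ is a simple domain with centre $\CC$ and that $\OO_r$ is a simple $D_r$-module. For any algebra $A$ the ideals of $D_r\otimes A$ are therefore the $D_r\otimes Q$, with $Q$ an ideal of $A$. All our simple modules have at most countable dimension, so their endomorphisms are scalars.

Let $\fl=\oplus_{j\geq0}\,\fg_j$ be the Lie algebra of polynomial vector fields in $t_1,\dots,t_d$ vanishing at the origin. The space $\fg_j$ has the basis $e_{\alpha,i}=t^\alpha\partial/\partial t_i$, $|\alpha|=j+1$, and $\fg_0=\mathfrak{gl}_d$. For $n\geq1$ put
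\[
\fl_n=\fl/\oplus_{j\geq n}\fg_j,\qquad A_n=U(\fl_n).
\]
An $\fl$-module has \emph{finite order} if it is an $A_n$-module for some $n$. For $u=\sum u_i\partial_i\in L$ set
\begin{equation}\label{eq:psi}
\psi_n(u)=u\otimes1+\sum_{i}\sum_{1\le|\alpha|\le n}\frac{\partial^\alpha u_i}{\alpha!}\otimes e_{\alpha,i}.
\end{equation}
This is the diagonal action of $u$ on $X\times X$, written in the coordinates $(x,x+t)$ and truncated in $t$. Hence it defines a homomorphism $\psi_n:U\to D\otimes A_n$ (see \cite{XL}, \cite{BIN}, \cite{P}). For $1\le|\alpha|\le n$ we have
\begin{equation}\label{eq:span}
1\otimes e_{\alpha,i}=\sum_{\beta\le\alpha}\binom\alpha\beta(-x)^{\alpha-\beta}\,\psi_n(x^\beta\partial_i).
\end{equation}

\begin{Definition}
Let $V$ be an $A_n$-module and $p\in X$ a point with maximal ideal $\fm_p$. The \emph{Verma module} $M_p(V)$ is the space $(D/D\fm_p)\otimes V$, on which $L$ acts through $\psi_n$.
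\end{Definition}

As $D/D\fm_p=\CC[\partial_1,\dots,\partial_d]$, this is the module induced from the subalgebra $\fm_pL$, which acts on $V$ through Taylor expansion at $p$, twisted by the character $-\operatorname{div}u(p)$.

We regard $L^{\otimes m}$ as a free $\OO_m$-module with the adjoint action of $L$. The image of $F\in L^{\otimes m}$ under the multiplication map to $U$ is denoted by $\pr F$. Let $\fd_{ij}\subset\OO_m$ be the ideal of the locus where the $i$-th and $j$-th points coincide, and let
\[
\fd_m=\prod_{i<j}\fd_{ij},\qquad J_{m,N}=\{\pr F\mid F\in\fd_m^N L^{\otimes m}\}.
\]
In particular $J_{0,N}=\CC$ and $J_{1,N}=L$. The space $J_{m,N}$ is non-zero, because $\fd_m^NL^{\otimes m}$ contains non-zero symmetric tensors. The ideals $\fd_{ij}$ are $L$-stable, so
\begin{equation}\label{eq:normal}
U\,J_{m,N}=J_{m,N}\,U .
\end{equation}

\section{Degenerate Verma modules and the morphism of degree 1.}

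Let $\Lambda=\oplus_{k=0}^d\Lambda^k$ be the exterior algebra on $dt_1,\dots,dt_d$. Write $\varepsilon_i$ for multiplication by $dt_i$ and $\iota_i$ for the dual contraction. The element $e_{ij}=t_i\,\partial/\partial t_j$ acts on $\Lambda$ as $\varepsilon_i\iota_j$, and the $\Lambda^k$ are pairwise non-isomorphic simple $\fg_0$-modules. So the image of $A_1$ in $\End\Lambda$ is
\[
A_0=\oplus_{k=0}^d\End\Lambda^k .
\]
Let $\psi_0:U\to D\otimes A_0$ be induced by $\psi_1$. For $n\ge1$ let $\fk_n$ be the kernel of the surjection $A_n\to A_{n-1}$. Put
\[
\nabla=\sum_i\partial_i\otimes\varepsilon_i,\qquad \iota_u=\sum_iu_i\otimes\iota_i .
\]
Then $\nabla^2=0$ and $\psi_0(u)=\nabla\iota_u+\iota_u\nabla$. Therefore
\begin{equation}\label{eq:cartan}
\psi_0(u)\nabla=\nabla\iota_u\nabla=\nabla\psi_0(u).
\end{equation}
Thus $\nabla$ gives non-zero morphisms $M_p(\Lambda^{k-1})\to M_p(\Lambda^k)$ for $1\le k\le d$. They have degree 1 in the sense of \cite{R2}.

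Let $T=\oplus_{m\geq1}L^{\otimes m}$. For $h\in\OO$ and $f\in T$ we write $h*f$ for the result of multiplying the first tensor factor by $h$.

\begin{Proposition}\label{pr:cond}
For $n\geq1$ the algebra $A_n$ has an ideal $\fc_n\subset\fk_n$ with the following properties.

$(a)$ For every $b\in D\otimes\fc_n$ there is $f\in T$ such that $\psi_n\pr{h*f}=hb$ for all $h\in\OO$.

$(b)$ A prime ideal of $A_n$ that contains $\fc_n$ contains $\fk_n$.
\end{Proposition}

\begin{proof}
Let $\mathcal R$ be the space of all $b\in D\otimes A_n$ for which an $f$ as in $(a)$ exists. Replacing $f$ by $g*f$ or by $f\otimes u$ shows that $\OO\mathcal R\subset\mathcal R$ and $\mathcal R\psi_n(L)\subset\mathcal R$. The identity $u\cdot(h*f)=u(h)*f+h*(u\cdot f)$ shows that $[\psi_n(L),\mathcal R]\subset\mathcal R$. By \eqref{eq:span}, $\OO$ and $\psi_n(L)$ generate $D\otimes A_n$, so $\mathcal R$ is a left ideal. Put
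\[
\fc_n=\{\xi\in\fk_n\mid 1\otimes\xi\in\mathcal R\}.
\]
This is a left ideal satisfying $(a)$. It is a right ideal by \eqref{eq:span}, since $1\otimes\xi$ commutes with $\OO$.

For $(b)$ take a linear form $\lambda$ and a vector $v$, and let
\[
f=(\lambda\otimes1-1\otimes\lambda)^{2n}\,\partial_v\otimes\partial_v\in L^{\otimes2},\qquad e=\lambda(t)^n\partial_v\in\fg_{n-1}.
\]
The tensor $h*f$ vanishes to order $2n$ on the diagonal. So only those terms of $\psi_n(u)\psi_n(u')$ that contain $2n$ derivatives of the coefficients of $u,u'$ contribute to $\psi_n\pr{h*f}$. These are the products of two terms with $|\alpha|=n$ and, if $n=1$, also the term in which $u\otimes1$ differentiates the first derivatives of $u'$. We obtain
\[
\psi_n\pr{h*f}=(-1)^n\binom{2n}{n}h\otimes e^2\quad(n\geq2),\qquad
\psi_1\pr{h*f}=-2h\otimes\bigl(e^2-\lambda(v)e\bigr).
\]

If $n\geq2$, the elements $e$ span the abelian ideal $\fg_{n-1}$ of $\fl_n$, and $e^2\in\fc_n$. Hence a power of $\fk_n=\fg_{n-1}A_n$ lies in $\fc_n$.

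If $n=1$, the element $e^2-\lambda(v)e$ kills $\Lambda$, so it lies in $\fc_1$. Thus $\fc_1$ contains $e_{ii}^2-e_{ii}$ and $e_{ij}^2$ for $i\neq j$. By the PBW theorem $A_1/\fc_1$ is finite-dimensional. The weights of its simple modules lie in $\{0,1\}^d$, so these modules are among the $\Lambda^k$.
\end{proof}

\begin{Proposition}\label{pr:nabla}
For every $b\in D\otimes\bigl(\oplus_{k=1}^d\Hom(\Lambda^k,\Lambda^{k-1})\bigr)$ there is $f\in T$ such that $\psi_0\pr{h*f}\,\nabla=\nabla\,hb\,\nabla$ for all $h\in\OO$.
\end{Proposition}

\begin{proof}
By \eqref{eq:cartan} the tensor $f=u^1\otimes\dots\otimes u^m$ serves for $b=\iota_{u^1}\psi_0(u^2\cdots u^m)$. The span $\mathcal H$ of these $b$ contains $1\otimes\iota_j$. It is stable under left multiplication by $\OO$ and right multiplication by $\psi_0(U)$. If $1\otimes\xi\in\mathcal H$, then $D\otimes\xi\subset\mathcal H$ because $\psi_0(\partial_i)=\partial_i\otimes1$, and $1\otimes\xi e_{ij}\in\mathcal H$ by \eqref{eq:span}. Hence $\mathcal H\supset D\otimes\sum_j\iota_jA_0$. It remains to note that $\sum_j\iota_j\Lambda^k=\Lambda^{k-1}$ for $1\le k\le d$.
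\end{proof}

For a non-trivial simple $\fl$-module $V$ of finite order we put
\[
I_p(V)=\begin{cases}\nabla M_p(\Lambda^{k-1})&\text{if } V\simeq\Lambda^k,\ 1\le k\le d,\\ M_p(V)&\text{otherwise.}\end{cases}
\]
We recover the following fact, which goes back to \cite{R1}.

\begin{Corollary}\label{co:simple}
The $L$-module $I_p(V)$ is simple.
\end{Corollary}

\begin{proof}
In the first case, for $0\ne w\in I_p(V)$ Proposition~\ref{pr:nabla} gives
$Uw\supset\nabla\,(D\otimes\Hom(\Lambda^k,\Lambda^{k-1}))\,w=I_p(V)$.
In the second case there is $n\geq1$ such that $V$ is an $A_n$-module with $\fk_nV\neq0$, and then $\fc_nV\neq0$. So the ideal $D\otimes\fc_n$ acts non-trivially, hence irreducibly, on the simple $D\otimes A_n$-module $M_p(V)$. This ideal lies in $\psi_n(U)$.
\end{proof}

\section{Tensor products and products of morphisms.}

A \emph{type} with $r$ \emph{places} is a sequence $\nu=(n_1,\dots,n_r)$ of non-negative integers. We number the places so that $n_i=0$ exactly for $i\le s$. Let $G\subset S_r$ be the stabilizer of $\nu$, and put
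\[
A'=\otimes_{i>s}A_{n_i},\quad \fc=\otimes_{i>s}\fc_{n_i},\quad
B=D_r\otimes A_0^{\otimes s}\otimes A',\quad B_\fc=D_r\otimes A_0^{\otimes s}\otimes\fc .
\]
An empty tensor product is $\CC$. The algebra $A'$ is the enveloping algebra of a finite-dimensional Lie algebra, so it is noetherian. All products below are taken in $D_r\otimes(\End\Lambda)^{\otimes s}\otimes A'$, with no sign rule. The group $G$ acts on this algebra by permuting the places, and we write $[y]=\sum_{\sigma\in G}\sigma(y)$.

For $k=(k_1,\dots,k_s)\in\{1,\dots,d\}^s$ put $\Lambda^k=\otimes_i\Lambda^{k_i}$ and $\Lambda^{k-1}=\otimes_i\Lambda^{k_i-1}$. For an ideal $Q$ of $A'$ let
\[
B^+_k(Q)=D_r\otimes\Hom(\Lambda^{k-1},\Lambda^k)\otimes Q,\qquad
B^-_k(Q)=D_r\otimes\Hom(\Lambda^{k},\Lambda^{k-1})\otimes Q,
\]
and let $B^+=\oplus_kB_k^+(A')$, $B^-=\oplus_kB_k^-(\fc)$. The $B$-subbimodules of $B^+$ are the sums $\oplus_kB^+_k(Q_k)$, where the $Q_k$ are ideals of $A'$.

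Let $\Psi=\Psi_\nu:U\to B^G$ be the iterated coproduct followed by $\otimes_i\psi_{n_i}$. With $\nabla_i$ denoting $\nabla$ at the $i$-th place, put
\[
\theta=\nabla_1\cdots\nabla_s,\qquad \Phi(a)=\Psi(a)\theta=\theta\Psi(a)\in(B^+)^G .
\]
If $\Phi(a)=\theta y\theta$ and $\Phi(a')=\theta y'\theta$, then for all $c,c'\in U$
\begin{equation}\label{eq:sand}
\Phi(cac')=\Phi(c)\,y\,\Phi(c'),\qquad \Phi(aca')=\theta y\,\Phi(c)\,y'\theta .
\end{equation}

\begin{Definition}
Let $\Phi_k(a)$ be the component of $\Phi(a)$ in $B_k^+(A')$. We put
\[
P(\nu,k,Q)=\{a\in U\mid\Phi_k(a)\in B_k^+(Q)\}.
\]
\end{Definition}

If $E$ is any non-zero $D_r$-module and $V$ is an $A'$-module with annihilator $Q$, then
\begin{equation}\label{eq:ann}
P(\nu,k,Q)=\Ann_U\,\theta\,(E\otimes\Lambda^{k-1}\otimes V),
\end{equation}
because $E$ is faithful. So $P(\nu,k,Q)$ is an ideal. It is proper if $Q$ is proper, and it does not change when the places are permuted. For $E=\OO_r$ the module in \eqref{eq:ann} is
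\begin{equation}\label{eq:module}
Z^{k_1}\otimes\dots\otimes Z^{k_s}\otimes(\OO_{r-s}\otimes V),
\end{equation}
where $Z^j$ is the module of exact $j$-forms on $X$. This is an exact functor of $V$. Taking $V=A'/Q_1Q_2$ we get
\begin{equation}\label{eq:mult}
P(\nu,k,Q_1)\,P(\nu,k,Q_2)\subset P(\nu,k,Q_1Q_2).
\end{equation}

In the rest of this section $n\geq1$ is any upper bound for the entries of $\nu$. For a map $\pi:\{1,\dots,m\}\to\{1,\dots,r\}$ let $\psi_\pi(u^1\otimes\dots\otimes u^m)$ be the ordered product of the elements $\psi_{n_{\pi(j)}}(u^j)$, the $j$-th of them put at the place $\pi(j)$. Then $\Psi\pr F=\sum_\pi\psi_\pi(F)$.

\begin{Lemma}\label{le:local}
If $\pi(i)=\pi(j)$ with $i\ne j$, then $\psi_\pi$ vanishes on $\fd_{ij}^{mn+1}L^{\otimes m}$. In particular $\Psi(J_{m,N})=0$ for $m>r$ and $N>mn$.
\end{Lemma}

\begin{proof}
By \eqref{eq:psi}, $\psi_\pi(F)$ depends only on the derivatives of $F$ of order at most $mn$ at the points $(p_{\pi(1)},\dots,p_{\pi(m)})$, $p\in X^r$.
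\end{proof}

From now on let $r\geq1$. The next proposition is our main tool.

\begin{Proposition}\label{pr:main}
For every $b\in B^-$ there is $N$ such that for each $h\in\fd_r^N$ there exists $a=a(h,b)\in U$ with the following properties.

$(a)$ $\Phi(a)=\theta\,[hb]\,\theta$.

$(b)$ Let $\nu'$ be a type with $r'\le r$ places and entries at most $n$. Then $\Psi_{\nu'}(a)=0$, unless $r'=r$ and some $\sigma\in S_r$ satisfies $n'_{\sigma(i)}\geq n_i$ for all $i$.
\end{Proposition}

\begin{proof}
We may assume that $b=b_1\otimes\dots\otimes b_r$. Choose $f_i\in T$ for $b_i$ by Proposition~\ref{pr:cond} or~\ref{pr:nabla}. For $h=h_1\otimes\dots\otimes h_r$ put $F=\otimes_i(h_i*f_i)$, and extend this linearly to all $h\in\OO_r$.

Consider one of the finitely many multihomogeneous components of $F$. It lies in some $L^{\otimes m}$, whose factors are divided into $r$ non-empty blocks. It is the product of a fixed tensor and of $h$, evaluated at the first points of the blocks. Let
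\[
\mathfrak a=\prod_{i,j\text{ in different blocks}}\fd_{ij}^{mn+1},\qquad
\mathfrak b=\sum_{i,j\text{ in one block}}\fd_{ij}^{mn+1}\qquad(i<j).
\]
Every $h\in\fd_r$ vanishes on the zero set of $\mathfrak a+\mathfrak b$. By the Nullstellensatz $\fd_r^N\subset\mathfrak a+\mathfrak b$ for large $N$. So for $h\in\fd_r^N$ we can write $F=F'+F''$, where the components of $F'$ lie in $\mathfrak aL^{\otimes m}$ and those of $F''$ in $\mathfrak bL^{\otimes m}$. Put $a=\pr{F'}$.

We compute $\Psi_{\nu'}(a)$ by Lemma~\ref{le:local}. A map $\pi$ contributes only if it sends different blocks to disjoint sets. This forces $r'=r$, and $\pi$ must send the $i$-th block to a single place $\sigma(i)$, for some $\sigma\in S_r$. For such $\pi$ we may replace $F'$ by $F$. For decomposable $h$, the term of $F$ belonging to $\sigma$ has the factor $\psi_{n'_{\sigma(i)}}\pr{h_i*f_i}$ at the place $\sigma(i)$. This factor is zero if $n'_{\sigma(i)}<n_i$, because $\fc_{n_i}\subset\fk_{n_i}$. This proves $(b)$.

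For $\nu'=\nu$ only the terms with $\sigma\in G$ remain. After multiplication by $\theta$ they become $\theta\,\sigma(hb)\,\theta$, which gives $(a)$.
\end{proof}

\begin{Lemma}\label{le:nonzero}
Let $Q$ be a prime ideal of $A'$, let $I\subset\fc$ be an ideal of $A'$ not contained in $Q$, and let $c,c'\in U\setminus P(\nu,k,Q)$. There is $b\in B^-_k(I)$ such that for every large $N$ some $h\in\fd_r^N$ satisfies $c\,a(h,b)\,c'\notin P(\nu,k,Q)$.
\end{Lemma}

\begin{proof}
Modulo $Q$, the elements $\Phi_k(c)$ and $\Phi_k(c')$ are non-zero matrices over the prime ring $D_r\otimes A'/Q$. So there is $b\in B_k^-(I)$, with only one non-zero matrix entry, for which $\Phi_k(c)\,b\,\Phi_k(c')\notin B_k^+(Q)$. By \eqref{eq:sand} and the Leibniz rule,
\[
\Phi_k(c\,a(h,b)\,c')\equiv\sum_{\sigma\in G}\sum_\alpha\partial^\alpha(\sigma h)\,w_{\sigma,\alpha}.
\]
Here the $w_{\sigma,\alpha}$ are finitely many elements of the free left $\OO_r$-module $B_k^+(A')/B_k^+(Q)$, independent of $h$, and $w_{1,0}\neq0$.

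Choose $p\in X^r$ with distinct components such that $w_{1,0}(p)\neq0$. By the Chinese remainder theorem there is $h\in\fd_r^N$ that equals $1$ to high order at $p$ and $0$ to high order at the other points of $Gp$. Then the sum takes the value $w_{1,0}(p)$ at $p$.
\end{proof}

Put $\chi_i(u)=\iota_u$ for $i\le s$ and $\chi_i(u)=\psi_{n_i}(u)$ for $i>s$. For $F\in L^{\otimes r}$ the element
\[
\chi(F)=\sum_{\sigma\in S_r}(\chi_1\otimes\dots\otimes\chi_r)(\sigma F)
\]
is $G$-invariant, and $\theta\chi(F)$ and $\chi(F)\theta$ lie in $B$.

\begin{Lemma}\label{le:absorb}
Let $y\in B_\fc^G$. If $N$ is large, then for all $F\in\fd_r^NL^{\otimes r}$
\[
\Phi\pr F=\theta\chi(F)\theta,\qquad \theta\,\chi(F)y\,\theta\in\Phi(U),\qquad\theta\,y\chi(F)\,\theta\in\Phi(U).
\]
\end{Lemma}

\begin{proof}
For $N>rn$ only bijections $\pi$ contribute to $\Psi\pr F$, and \eqref{eq:cartan} gives the first formula. By the Leibniz rule there are $N_0$ and $b_1,\dots,b_l\in B^-$, independent of $F$ and $N$, such that each of $\chi(F)y$ and $y\chi(F)$ has the form $\sum h_jb_j$ with $h_j\in\fd_r^{N-N_0}$. Being $G$-invariant, this element equals $|G|^{-1}\sum[h_jb_j]$. Now apply Proposition~\ref{pr:main}.
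\end{proof}

\begin{Lemma}\label{le:galois}
If $Y$ is a subspace of $(B^+)^G$, then $(B_\fc YB_\fc)^G=B_\fc^G\,Y\,B_\fc^G$.
\end{Lemma}

\begin{proof}
We work in the skew group algebra of $G$ and put $\epsilon=|G|^{-1}\sum\sigma$. As a $D_r$-bimodule, $B^+\sigma$ is a direct sum of copies of the simple bimodule $D_r\sigma$. An isomorphism $D_r\sigma\simeq D_r\tau$ gives $0\neq w\in D_r$ with $w\,\tau(h)=\sigma(h)\,w$ for all $h\in\OO_r$, and principal symbols show that $\sigma=\tau$. Hence a $D_r$-subbimodule of $\oplus_\sigma B^+\sigma$ contains the components of each of its elements. In particular $y\in D_r\,y\epsilon\,D_r$ for $y\in Y$.

Now $y\epsilon=\epsilon y\epsilon$ and $\epsilon B_\fc\epsilon=B_\fc^G\epsilon$. So for $w\in(B_\fc YB_\fc)^G$ we get
\[
w\epsilon=\epsilon w\epsilon\in\epsilon B_\fc\,\epsilon Y\epsilon\,B_\fc\epsilon=B_\fc^G\,Y\,B_\fc^G\,\epsilon .
\]
The opposite inclusion is clear.
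\end{proof}

\section{The length of a prime ideal.}

We identify $S^m(L)$ with the symmetric tensors in $L^{\otimes m}$. For the Witt algebra part $(a)$ of the next proposition is a theorem of \cite{FKK}.

\begin{Proposition}\label{pr:length}
$(a)$ A non-zero $L$-submodule of $S^m(L)$, $m\geq1$, contains $S^m(L)\cap\fd_m^NL^{\otimes m}$ for some $N$.

$(b)$ A non-zero ideal of $U$ contains $J_{m,N}$ for some $m,N$.
\end{Proposition}

\begin{proof}
Take $\nu=(1,\dots,1)$ with $m$ places, so that $\theta=1$ and $G=S_m$. The adjoint module is $\OO\otimes V$, where $V$ is the $\fg_0$-module of constant vector fields. The identity matrix acts on $V$ as $-1$, so $V$ is none of the $\Lambda^k$, and $\fc_1$ maps onto $\End V$. Thus $B^-$ acts on $L^{\otimes m}$ as $D_m\otimes\End V^{\otimes m}$, that is, irreducibly.

Let $0\neq F_0\in S^m(L)$, and let $F_1,\dots,F_l$ be an $\OO_m$-basis of $L^{\otimes m}$. Choose $b_j\in B^-$ with $b_jF_0=F_j$. For $N$ large and $h\in\fd_m^N$ we have
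\[
a(h,b_j)\cdot F_0=\sum_{\sigma\in S_m}\sigma(hF_j).
\]
This proves $(a)$.

For $(b)$ we may assume the ideal is proper. Identify $U$ with $\oplus_mS^m(L)$ as an $L$-module, and let $F_0$ be the top component of a non-zero element of the ideal. By Proposition~\ref{pr:main}$(b)$ the elements $a(h,b_j)$ kill the lower components. So the ideal contains $\sum_\sigma\pr{\sigma F}$ for all $F\in\fd_m^NL^{\otimes m}$. The bracket $L^{\otimes2}\to L$ vanishes on $\fd_2^2L^{\otimes2}$. Hence $\pr{\sigma F}=\pr F$ for these $F$ once $N\geq2$.
\end{proof}

\begin{Definition}
The \emph{length} of a non-zero prime ideal $P$ is the least $r\geq0$ such that $J_{r+1,N}\subset P$ for some $N$.
\end{Definition}

If $P$ has length $r$, it contains no $J_{r,N}$. By \eqref{eq:normal}, for every $N$
\begin{equation}\label{eq:cancel}
c\,J_{r,N}\subset P\ \text{ or }\ J_{r,N}\,c\,J_{r,N}\subset P\quad\Longrightarrow\quad c\in P.
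\end{equation}
The only prime ideal of length $0$ is $LU$.

\begin{Proposition}\label{pr:cover}
A prime ideal $P$ of length $r\geq1$ contains $\ker\Psi_\nu$ for a type $\nu=(n,\dots,n)$ with $r$ places.
\end{Proposition}

\begin{proof}
We use a version with $r$ points of the cover from \cite{BF}. Choose $n\geq1$ with $J_{r+1,n}\subset P$. Let $E=L^{\otimes r}\otimes U/P$, where $L$ acts on $U/P$ by left multiplication and $\OO_r$ acts on the first factor. This is a module over the smash product $\OO_r\#U$. The map $\mu:E\to U/P$, $F\otimes c\mapsto\pr Fc$, commutes with $L$. Put
\[
K=\{w\in E\mid\mu(\fd_r^Mw)=0\text{ for some }M\}.
\]
Since $\fd_r^M$ is $L$-stable, $K$ is an $\OO_r\#U$-submodule. The quotient $\bar E=E/K$ has no $\fd_r$-torsion.

Extend $\Psi$ to a homomorphism $\tilde\Psi:\OO_r\#U\to B$ that is the identity on $\OO_r$. We claim that $\ker\tilde\Psi$ kills $\bar E$.

Let $\mathfrak j=\prod_{i\le r}\fd_{i,r+1}$, so that $\fd_{r+1}=\fd_r\mathfrak j$. Take $\xi=\sum h_j\otimes u^j\in\mathfrak j^{n+1}(\OO_r\otimes L)$. Then
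\[
\xi\,(F\otimes c)=\sum h_j(u^j\cdot F)\otimes c+\sum h_jF\otimes u^jc .
\]
The first sum involves only the 1-jets of $\xi$ along the zero set of $\mathfrak j$, so it is zero. The second lies in $K$, because $\fd_r^n\sum h_jF\otimes u^j\subset\fd_{r+1}^nL^{\otimes(r+1)}$. Thus $\xi$ kills $\bar E$.

Now let $0\ne\delta\in\fd_r$ and $R=\OO_r[\delta^{-1}]$. The ideals $\fd_{i,r+1}$ are pairwise comaximal in $R\otimes\OO$. By \eqref{eq:psi} and the Chinese remainder theorem, $\tilde\Psi$ induces an $R$-linear isomorphism of Lie algebras
\[
(R\otimes L)/\mathfrak j^{n+1}(R\otimes L)\ \simeq\ \Der R\oplus\bigl(R\otimes\fl_n^{\oplus r}\bigr).
\]
So $R$, the partial derivatives on $X^r$ and $\fl_n^{\oplus r}$ act on $\bar E[\delta^{-1}]$, and they satisfy the defining relations of $B[\delta^{-1}]$. Hence $\OO_r\#U$ acts on $\bar E[\delta^{-1}]$ through $\tilde\Psi$. As $\delta$ is arbitrary and $\bar E$ has no $\fd_r$-torsion, the claim follows.

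Let $a\in\ker\Psi$ have PBW degree $l$. There are $a_\alpha\in\OO_r\#U$ such that $ah=\sum_{|\alpha|\le l}\partial^\alpha(h)\,a_\alpha$ for all $h\in\OO_r$. We have $\tilde\Psi(ah)=0$. Taking for $h$ the monomials in order of increasing degree, we get $\tilde\Psi(a_\alpha)=0$. Let $F_j$ run over an $\OO_r$-basis of $L^{\otimes r}$. By the claim there is $M$ with $\mu(\fd_r^Ma_\alpha(F_j\otimes1))=0$ for all $\alpha,j$. For $h\in\fd_r^{M+l}$ this gives, in $U/P$,
\[
a\pr{hF_j}=\mu\bigl(ah(F_j\otimes1)\bigr)=0 .
\]
So $aJ_{r,M+l}\subset P$, and $a\in P$ by \eqref{eq:cancel}.
\end{proof}

\section{Prime ideals.}

We call a triple $(\nu,k,Q)$ \emph{reduced} if $Q$ is a prime ideal of $A'$ and for no $i>s$ does $Q$ contain the ideal $\fk_{n_i}$ of the $i$-th factor. Then $\fc\not\subset Q$, by Proposition~\ref{pr:cond}$(b)$. The type with no places is allowed. It gives the ideal $LU$.

\begin{Theorem}\label{th:prime}
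$(a)$ For a reduced triple, $P(\nu,k,Q)$ is a non-zero prime ideal of $U$.

$(b)$ Two reduced triples give the same ideal if and only if they differ by a permutation of the places.

$(c)$ Every non-zero prime ideal of $U$ is obtained in this way.
\end{Theorem}

\begin{proof}
$(a)$ The ideal is non-zero by Lemma~\ref{le:local}. It is prime by Lemma~\ref{le:nonzero} with $I=\fc$.

$(b)$ Suppose that $P(\nu,k,Q)=P(\nu',k',Q')$, where $r'\le r$ and $r\geq1$. Let $n$ bound the entries of both types. By Lemma~\ref{le:nonzero} with $c=c'=1$, some $a(h,b)$ lies outside this ideal, so $\Psi_{\nu'}(a(h,b))\neq0$. By Proposition~\ref{pr:main}$(b)$, $r'=r$ and a permutation of $\nu'$ dominates $\nu$ entry by entry. By symmetry we may assume $\nu'=\nu$.

Let $I$ be the intersection of $\fc$ with all $\sigma Q$ such that $\sigma\in G$ and $\sigma k=k'$. Take $b\in B^-_{k'}(I)$ and $\tau\in G$. The term $\theta\,\tau(hb)\,\theta$ lies in $B^+_{\tau k'}(\tau I)$, and $\tau I\subset Q$ if $\tau k'=k$. Hence all the $a(h,b)$ lie in $P(\nu,k,Q)=P(\nu,k',Q')$. By Lemma~\ref{le:nonzero} we must have $I\subset Q'$. So $\sigma Q\subset Q'$ for some $\sigma$ with $\sigma k=k'$. In the same way $\sigma'Q'\subset Q$ for some $\sigma'\in G$. As $G$ is finite, $\sigma Q=Q'$.

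$(c)$ Let $P$ be a prime ideal of length $r\geq1$. By Proposition~\ref{pr:cover} there are types $\nu$ with $r$ places such that $P$ contains some ideal $P(\nu,k,Q)$. Fix such a type with $\sum n_i$ minimal.

The elements of $\Phi(U)$ are $G$-invariant, so a subbimodule of $B^+$ and the intersection of its $G$-translates have the same preimage under $\Phi$. Hence there are $G$-stable subbimodules $\fq=\oplus_kB_k^+(Q_k)$ with $\Phi^{-1}(\fq)\subset P$. Since $A'$ is noetherian, we can take $\fq$ maximal among them. We have $\Phi^{-1}(\fq)=\bigcap_kP(\nu,k,Q_k)$, and each proper $Q_k$ contains a product of prime ideals that contain it. By \eqref{eq:mult} there are $k$ and a prime ideal $Q\supset Q_k$ with
\[
P(\nu,k,Q)\subset P .
\]

\emph{The triple $(\nu,k,Q)$ is reduced.} Suppose that $Q$ contains $\fk_{n_i}$ at the place $i$. If $n_i\geq2$, we can lower $n_i$ by one without changing the ideal, contrary to minimality.

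If $n_i=1$, then $V=A'/Q$ decomposes as $\oplus_j\Lambda^j\otimes V_j$, with $\Lambda^j$ at the place $i$. The corresponding summand of \eqref{eq:module} has the module $\Omega^j$ of $j$-forms as a tensor factor. Now $\Omega^j$ has a filtration with quotients $Z^j$, $H^j(X)$ and $Z^{j+1}$, where $Z^0=Z^{d+1}=0$ and $L$ acts trivially on the de Rham cohomology $H^j(X)$. This gives a finite filtration of \eqref{eq:module}, and $P$ contains the annihilator of one of its non-zero quotients. A quotient with the factor $H^j(X)$ is killed by some $J_{r,N}$, by Lemma~\ref{le:local} for $r-1$ places. This is excluded because $P$ has length $r$. The other quotients have the form \eqref{eq:module} with $n_i$ replaced by $0$, and they are excluded by minimality.

\emph{We have $P\subset P(\nu,k,Q)$.} Consider the $G$-stable subbimodule
\[
\fq'=\fq+B_\fc\,\Phi(P)\,B_\fc ,
\]
and let $c\in\Phi^{-1}(\fq')$. Averaging over $G$ and using Lemma~\ref{le:galois}, we write
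\[
\Phi(c)=w+\sum_ly_l\,\Phi(a_l)\,y'_l,\qquad w\in\fq,\quad a_l\in P,\quad y_l,y'_l\in B_\fc^G .
\]
Take $N$ large and $F,F'\in\fd_r^NL^{\otimes r}$. By Lemma~\ref{le:absorb} there are $g_l,g'_l\in U$ with $\Phi(g_l)=\theta\chi(F)y_l\theta$ and $\Phi(g_l')=\theta y'_l\chi(F')\theta$. Then \eqref{eq:sand} gives
\[
\Phi\Bigl(\pr F\,c\,\pr{F'}-\sum_lg_la_lg'_l\Bigr)=\theta\chi(F)\,w\,\chi(F')\theta\in\fq .
\]
So $J_{r,N}\,c\,J_{r,N}\subset P$, and $c\in P$ by \eqref{eq:cancel}. Thus $\Phi^{-1}(\fq')\subset P$, and $\fq'=\fq$ by maximality.

Let $B_k^+(I)$ be the $k$-th component of $B\,\Phi(P)\,B$. We have shown that $\fc I\fc\subset Q_k\subset Q$. As $Q$ is prime and $\fc\not\subset Q$, we get $I\subset Q$. This is the required inclusion.
\end{proof}

\begin{Corollary}\label{co:cp}
If $d=1$, then $U/P$ is a domain for every prime ideal $P$.
\end{Corollary}

\begin{proof}
We may assume that $P=P(\nu,k,Q)$. The Lie algebras $\fl_n$ are solvable, so every prime quotient of $A'$ is a domain \cite[Theorem 3.7.2]{D1}. The filtration by order shows that $D_r\otimes A'/Q$ is a domain too. Since $\Lambda^0$ and $\Lambda^1$ are one-dimensional, $\Phi_k$ modulo $Q$ is a homomorphism to this domain multiplied by the non-zero element $\theta$. So $P$ is the kernel of that homomorphism.
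\end{proof}

\section{Primitive ideals.}

Let $\mathcal P$ be the set of annihilators in $U(\fl)$ of the non-trivial simple $\fl$-modules of finite order.

\begin{Theorem}\label{th:prim}
Let $p_1,\dots,p_r\in X$ be distinct points, $r\geq0$, and let $V_1,\dots,V_r$ be non-trivial simple $\fl$-modules of finite order. Then the $L$-module
\[
I_{p_1}(V_1)\otimes\dots\otimes I_{p_r}(V_r)
\]
is simple, and its annihilator depends only on the multiset $\{\Ann V_1,\dots,\Ann V_r\}$. This defines a bijection from the finite multisets of elements of $\mathcal P$ onto the non-zero primitive ideals of $U$.
\end{Theorem}

We need some facts on primitive algebras. Consider the following property of an algebra $R$:
\begin{equation}\label{eq:S}
\xi w\eta=\eta w\xi\ \text{ for all }w\in R,\quad\xi\ne0\qquad\Longrightarrow\qquad\eta\in\CC\xi .
\end{equation}
A primitive algebra of at most countable dimension has this property. Indeed, take $v$ in a faithful simple module with $\xi v\neq0$. If $\xi v$ and $\eta v$ were independent, the density theorem would give $w$ with $w\xi v=0$ and $w\eta v=v$, whence $\xi v=0$. So $\eta v=\lambda\xi v$. Then $(\eta-\lambda\xi)R\,\xi v=0$ and $\eta=\lambda\xi$.

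We shall also use a theorem of Dixmier and Moeglin \cite{D2}, \cite{M}: a prime ideal $Q$ of the enveloping algebra $A$ of a finite-dimensional complex Lie algebra is primitive if the ring of fractions of $A/Q$ has centre $\CC$. This condition holds if $A/Q$ satisfies \eqref{eq:S}, since every central fraction $\zeta$ admits $0\ne\xi\in A/Q$ with $\zeta\xi\in A/Q$.

The next lemma is standard.

\begin{Lemma}\label{le:tensor}
A primitive ideal $Q$ of $A'$ is the annihilator of a tensor product of simple $A_{n_i}$-modules.
\end{Lemma}

\begin{proof}
Write $A'=A_{n_{s+1}}\otimes A''$, and let $R$, $S$ be the images of the two factors in $A'/Q$. They are prime and inherit \eqref{eq:S}, so they are primitive. By induction it suffices to show that $R\otimes S\to A'/Q$ is injective.

Suppose not, and let $\sum_{l=1}^m\xi_l\otimes\eta_l$ be a non-zero element of the kernel with $m$ minimal. For $w\in R$ the element $\sum_l(\xi_lw\xi_1-\xi_1w\xi_l)\otimes\eta_l$ of the kernel is shorter, so it vanishes. By \eqref{eq:S} we get $m=1$. Then $\xi_1(A'/Q)\eta_1=0$, although $A'/Q$ is prime.
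\end{proof}

\begin{proof}[Proof of the theorem]
Each vector of $I_p(V)$ is killed by $\fm_p^ML$ for large $M$. By the Chinese remainder theorem, an $L$-submodule of the tensor product is therefore stable under $L^{\oplus r}$. So the tensor product is simple by Corollary~\ref{co:simple}.

Number the factors so that $V_i\simeq\Lambda^{k_i}$ exactly for $i\le s$. Put $n_i=0$ for $i\le s$. For $i>s$ let $n_i\ge1$ be the least $n$ such that $V_i$ is an $A_n$-module. Let $Q$ be the annihilator of the simple $A'$-module $\otimes_{i>s}V_i$. It is generated by the ideals $\Ann V_i$ and determines them, and $(\nu,k,Q)$ is reduced. By \eqref{eq:ann} the annihilator of our module is $P(\nu,k,Q)$. By Theorem~\ref{th:prime} the map on multisets is well defined and injective.

In view of Theorem~\ref{th:prime}$(c)$ and Lemma~\ref{le:tensor}, it remains to show that $Q$ is primitive whenever $P=P(\nu,k,Q)$ is primitive and the triple is reduced, with $r\ge1$. Let $\mathcal K$ be the centre of the ring of fractions of $A'/Q$, and let $G_0\subset G$ be the stabilizer of $(k,Q)$. The field $\mathcal K$ is finite over $\mathcal K^{G_0}$. So it is enough to prove that every $\zeta\in\mathcal K^{G_0}$ is a scalar.

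A bar will denote reduction modulo $Q$. Let $I$ be the intersection of $\fc$ with all $\sigma Q$ such that $\sigma k=k$ and $\sigma\in G\setminus G_0$. Then $I\not\subset Q$, and the ideal $I'=\{\xi\in I\mid\zeta\bar\xi\in\bar I\}$ is not contained in $Q$ either. Choose $b\in B_k^-(I')$ by Lemma~\ref{le:nonzero} with $c=c'=1$, and choose $b'\in B_k^-(I)$ with $\bar b'=\zeta\bar b$. For a suitable $h$ both $a=a(h,b)$ and $a'=a(h,b')$ are defined, and $a\notin P$.

By the choice of $I$, only the terms with $\sigma\in G_0$ contribute to $\bar\Phi_k(a)$ and $\bar\Phi_k(a')$. Hence $\bar\Phi_k(a')=\zeta\bar\Phi_k(a)$. For $c\in U$ we have $\Phi(aca')=\Psi(ac)\Phi(a')$ and $\Phi(a'ca)=\Phi(a')\Psi(ca)$, so
\[
\bar\Phi_k(aca')=\zeta\,\bar\Phi_k(aca)=\bar\Phi_k(a'ca).
\]
By \eqref{eq:S} for $U/P$ we get $a'-\lambda a\in P$ for some $\lambda\in\CC$. Then $(\zeta-\lambda)\bar\Phi_k(a)=0$, and $\zeta=\lambda$.
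\end{proof}

\section{The Virasoro algebra.}\label{sec:vir}

Now let $L=\CC[x,x^{-1}]\partial$, and let $\Vir=L\oplus\CC C$ be the central extension given by the cocycle $\omega(u,v)=\frac1{12}\operatorname{Res}u'''v$. We identify $L^{\otimes m}$ with the Laurent polynomials in $z_1,\dots,z_m$. The action is
\[
u\cdot F=\sum_i\bigl(u(z_i)\,\partial_{z_i}F-u'(z_i)F\bigr),
\]
and $\fd_m$ is generated by $\Delta=\prod_{i<j}(z_i-z_j)$. For $F\in S^m(L)$ put
\[
\omega(u,F)=\tfrac1{12}\operatorname{Res}_{z_1=0}u'''(z_1)F\in S^{m-1}(L).
\]
The following statement is Etingof's conjecture from \cite{FKK}: the extension of $S^m(L)$ by $S^{m-1}(L)$ defined by $\omega$ does not split over $\Delta^{2N}S^m(L)$.

\begin{Proposition}\label{pr:etingof}
Let $m\geq1$ and $N\geq0$. There is no linear map $\rho:\Delta^{2N}S^m(L)\to S^{m-1}(L)$ such that $\rho(u\cdot F)=u\cdot\rho(F)+\omega(u,F)$ for all $u$ and $F$.
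\end{Proposition}

\begin{proof}
Fix distinct $p_2,\dots,p_m\in\CC^*$ and an integer $l$. Put $g(y)=y^l\prod_{i\geq2}(y-p_i)^2$ and
\[
W(y,z)=g(y)\,\Delta(z)^{2N}\prod_{i=1}^m(y-z_i)^3=\sum_ju_j(y)F_j(z),
\]
where $u_j=y^jg(y)$ and $F_j\in\Delta^{2N}S^m(L)$. Then
\[
\sum_ju_j\cdot F_j=\sum_i(\partial_{z_i}W-\partial_yW)\big|_{y=z_i}=0 .
\]
If $\rho$ exists, it follows that $\sum_ju_j\cdot\rho(F_j)+\sum_j\omega(u_j,F_j)=0$. Evaluate this at $(p_2,\dots,p_m)$. The first sum vanishes, because every $u_j$ has a double zero at every $p_i$. The second sum is $\frac1{12}\operatorname{Res}_{z_1=0}\partial_y^3W|_{y=z_1}$, and its value is
\[
\tfrac12\operatorname{Res}_{z=0}\,z^l\,\Delta(z,p_2,\dots,p_m)^{2N}\prod_{i\geq2}(z-p_i)^5 .
\]
This is non-zero for a suitable $l$, a contradiction.
\end{proof}

The passage from Proposition~\ref{pr:etingof} to simplicity is due to \cite{FKK}. We include it for completeness.

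\begin{Theorem}\label{th:vir}
$(a)$ For $c\neq0$ the algebra $U(\Vir)/(C-c)$ is simple.

$(b)$ The prime ideals of $U(\Vir)$ are $0$, the ideals $(C-c)$ for $c\in\CC$, and the preimages of the ideals of $U(L)$ listed in Theorem~\ref{th:prime}. All of them are completely prime.

$(c)$ The primitive ideals of $U(\Vir)$ are the ideals $(C-c)$ for $c\in\CC$ and the preimages of the ideals listed in Theorem~\ref{th:prim}.
\end{Theorem}

\begin{proof}
$(a)$ The algebra has a PBW filtration with associated graded algebra $S(L)$. Let $I$ be a proper non-zero ideal, and let $m\geq1$ be the least degree of a non-zero element of $I$. The symbols of degree $m$ of elements of $I$ form a non-zero submodule of $S^m(L)$. By Proposition~\ref{pr:length}$(a)$ it contains some $\Delta^{2N}S^m(L)$.

For $F$ in this space there is a unique element $R(F)$ of degree less than $m$ with $\pr F+R(F)\in I$, and $R$ is linear. We have $[u,\pr F]=\pr{u\cdot F}+cm\pr{\omega(u,F)}$. By uniqueness,
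\[
R(u\cdot F)=[u,R(F)]+cm\pr{\omega(u,F)} .
\]
The symbol of degree $m-1$ of $R(F)/cm$ is a map $\rho$ excluded by Proposition~\ref{pr:etingof}.

$(b)$ The proofs of Propositions~\ref{pr:length}$(a)$ and~\ref{pr:etingof}, and hence of $(a)$, remain valid after extending the scalars to any field containing $\CC$. For the field $\CC(C)$ and $c=C$ they show that every non-zero ideal of $U(\Vir)$ meets $\CC[C]$ non-trivially. So a non-zero prime ideal contains some $C-c$. The algebras $U(\Vir)$ and $U(\Vir)/(C-c)$ are domains. It remains to apply $(a)$, Theorem~\ref{th:prime} and Corollary~\ref{co:cp}.

$(c)$ The element $C$ acts on a simple module as a scalar, so $0$ is not primitive. By $(a)$ and Theorem~\ref{th:prim}, only the ideal $(C)$ needs attention. By the Kac determinant formula \cite{KR}, the usual highest weight Verma module with central charge $0$ and generic highest weight is simple. It is free over $U(\CC[x^{-1}]\partial)$. This subalgebra contains the non-zero element $\pr{\prod_{i<j}(z_i^{-1}-z_j^{-1})^{2N}}$ of $J_{m,N}$. So no $J_{m,N}$ kills the module, and it is faithful over $U(L)$ by Proposition~\ref{pr:length}$(b)$.
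\end{proof}

In Theorem~\ref{th:prim} the degenerate modules entered only through the morphism $\nabla$. For $E(5,10)$ there are also morphisms of higher degrees \cite{R2}, and we have no analogue of Proposition~\ref{pr:nabla} for them. We expect a similar answer all the same.

\begin{Conjecture}
Let $L$ be the Lie superalgebra $E(5,10)$ with polynomial coefficients. Every non-zero annihilator of a simple $L$-supermodule is the annihilator of a finite tensor product of simple quotients of Verma modules, induced at distinct points of $\CC^5$ from simple modules of finite order.
\end{Conjecture}

\end{document}
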